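# The multiple futile cycle is dynamically universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** The multiple futile cycle is the standard mass action model of a protein that is phosphorylated sequentially and distributively at $n$ sites by one kinase and one phosphatase. We prove that every smooth flow, in any dimension, occurs to arbitrary $C^r$ accuracy on an attracting invariant manifold of this network when $n$ is large. Consequently the network admits every hyperbolic attractor, every local bifurcation with cyclic linear part, and infinitely many coexisting stable limit cycles. We also prove that three sites suffice for stable oscillation and for horseshoes. With Vassena's theorem for two sites, this shows that Hopf bifurcation occurs if and only if $n\ge3$.

## 1. Introduction

The $n$-site futile cycle $\mathcal F_n$ is the mass action network

$$
S_{i-1}+E\ \underset{k_i^-}{\overset{k_i^+}{\rightleftharpoons}}\ C_i\xrightarrow{k_i^c}S_i+E,\qquad
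S_i+F\ \underset{l_i^-}{\overset{l_i^+}{\rightleftharpoons}}\ D_i\xrightarrow{l_i^c}S_{i-1}+F,\qquad 1\le i\le n .
$$

Concentrations are written in lower case. Fixing the total amounts of substrate, kinase $E$ and phosphatase $F$ gives a *positive class* of dimension $3n$.

Banaji, Boros and Hofbauer [2] proved that mass action networks inherit local bifurcations from suitable subnetworks. Their aim was to identify biologically relevant networks with exotic dynamics. Conradi and Shiu [7] ask specifically which protein modification networks can oscillate. We address both questions for $\mathcal F_n$, the most studied such network.

### Previous results

- $\mathcal F_1$ is globally convergent (Angeli and Sontag [1]).
- $\mathcal F_n$ has at most $2n-1$ equilibria in a positive class (Wang and Sontag [23]). It can have $\lfloor n/2\rfloor+1$ stable ones. This "unlimited multistability" was found by Thomson and Gunawardena [21] and proved by Feliu, Rendall and Wiuf [10].
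- After partial results [4, 9], Vassena [22] proved in 2026 that $\mathcal F_2$ has no Hopf bifurcation.
- Oscillations are known for other phosphorylation mechanisms, including mixed [6], cyclic [5] and cascaded [12] ones.
- Networks designed for the purpose can approximate arbitrary dynamics; see for example [8].

To my knowledge, no Hopf bifurcation, periodic orbit or chaotic set had been established in $\mathcal F_n$ for any $n$.

### New results

Smooth means $C^\infty$. A *family* is a smooth vector field $X_\mu(x)$ depending smoothly on a finite-dimensional parameter $\mu$. We regard it as a vector field in $(x,\mu)$ with $\dot\mu=0$. A single vector field is a family with no parameters.

A submanifold to which a vector field is tangent has *normal rate* $R$ over a compact set $K$ if, for some constant $C$, the linearised flow on its quotient normal bundle has norm at most $Ce^{-Rt}$ along every orbit segment in $K$ of duration $t$.

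**Definition.** Let $K$ be a compact subset of the domain of a family $X$, let $r\ge2$, and let $\delta,R>0$. A *$(K,r,\delta,R)$-realisation* of $X$ in $\mathcal F_n$ consists of a positive class $\mathcal S$, smooth positive rate constants $\kappa(\mu)$, and a $C^{r+1}$ embedding $(x,\mu)\mapsto(\iota_\mu(x),\mu)$ of a neighbourhood of $K$, with $\iota_\mu(x)\in\mathcal S$, such that:

1. the mass action field is tangent to the image, and its pull-back $\tilde X$ satisfies $\|\tilde X-X\|_{C^r(K)}<\delta$;
2. the image has normal rate $R$ over the image of $K$.

We call $X$ *$n$-realisable* if it has a realisation in $\mathcal F_n$ for every $(K,r,\delta,R)$. We call $X$ *realisable* if, for every $(K,r,\delta,R)$, it has a realisation in $\mathcal F_n$ for all sufficiently large $n$.

If $K$ is a closed manifold, its image is an exactly invariant, exponentially attracting manifold. A matrix is *cyclic* if each eigenvalue has a single Jordan block.

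**Theorem A (universality).**

1. *Every smooth vector field on a manifold is realisable.*
2. *If $X_0$ has an equilibrium $x_0$ with cyclic linearisation, then the family $X_\mu$ is realisable on a neighbourhood of $(x_0,0)$.*
3. *Let $X_\mu$ be a family on a closed manifold $M$. If $X_0$ has finitely many equilibria, all with cyclic linearisation, then the family is realisable on a neighbourhood of $M\times\{0\}$.*

As in [2, §2], a *local bifurcation* is defined by finitely many smooth, coordinate-independent conditions on a jet of the vector field at an equilibrium. It occurs in a higher-dimensional system if it occurs on an attracting locally invariant manifold.

**Corollary B.**

1. *Suppose a local bifurcation occurs, transversely unfolded, in some family at an equilibrium with cyclic linearisation. Then for all large $n$ it occurs in $\mathcal F_n$, transversely unfolded along a smooth family of rate constants.*
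2. *Each hyperbolic attractor of a smooth flow occurs, up to orbit equivalence, as an attractor of $\mathcal F_n$ for all large $n$.*
3. *For all large $n$, there are rate constants for which $\mathcal F_n$ has infinitely many stable limit cycles in one positive class.*

Part 1 covers all generic local bifurcations of codimension at most three, since a noncyclic linearisation on the centre subspace has codimension at least four. It also covers degenerate folds, degenerate Hopf points and single nilpotent blocks of arbitrarily high codimension.

**Theorem C (three sites).** *For every $n\ge3$, the family*

$$x'''=\mu_1+\mu_2x'+\mu_3x''+x^2,\qquad \mu\in\mathbb R^3, \tag{1}$$

*is $n$-realisable. Moreover, $\mathcal F_n$ admits a supercritical Hopf bifurcation producing stable limit cycles, and it admits a suspended hyperbolic horseshoe. Hence, by [1, 22], $\mathcal F_n$ admits a Hopf bifurcation if and only if $n\ge3$.*

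The cyclicity hypothesis for bifurcations cannot be dropped. At the eigenvalue zero it is necessary.

**Proposition D.** *At every positive equilibrium of $\mathcal F_n$, the Jacobian on the positive class has kernel of dimension at most one.*

The constructions use widely separated rate constants, and no claim is made about physiological values. We give no bound on $n$ in Theorem A. Whether $\mathcal F_2$ can have periodic orbits is not decided here.

### Method

As in [2], we use regular and singular perturbations. Here we iterate them inside one network. First we reduce $\mathcal F_n$ to a chain of filters controlled by one scalar feedback (§3). Small-signal limits then let this chain compute any polynomial in the derivatives of its input, which gives every scalar equation of any order (§4). Finally, we embed a generic flow as an attracting manifold of such an equation (§5).

The notion of realisation is borrowed from the theory of parabolic equations [17]. Section 4 uses Volterra expansions and iterated integrals. Section 5 uses Takens' derivative coordinates [20] and stabilisation by a weighted Gramian [15].

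## 2. Operations that preserve realisability

We use the persistence theorem for normally hyperbolic manifolds ([11], [13, Theorem 4.1]) in the following form.

**(P)** *Let $V$ be a closed smooth invariant submanifold of a smooth vector field $Y$. Suppose the linearised flow on $TV$ is $O(e^{L|t|})$, where $L\ge0$, and $V$ has normal rate $R_0>kL$. Then every vector field sufficiently $C^k$-close to $Y$ near $V$ has an invariant $C^k$ graph over $V$ with normal rate $R_0/2$. The graph tends to $V$ in $C^k$ as the perturbation tends to zero.*

We will apply (P) when some variables $u$, with $\dot u=0$ in the unperturbed system, range over a compact smooth domain $\Omega$. We only need the conclusion near a compact set $K\subset\operatorname{int}\Omega$. To remove the boundary, take the double $\hat\Omega$ and a smooth map $\hat\Omega\to\Omega$ that is the identity near one copy of $K$. Pull back the unperturbed system, and multiply the perturbation by a fixed cut-off equal to one near that copy. We call this *doubling*.

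We write $X_\varepsilon\to X$ if each compact subset of the domain of $X$ lies in the domain of $X_\varepsilon$ for small $\varepsilon>0$, and all derivatives converge uniformly on it. A matrix is *Hurwitz* if its eigenvalues have negative real parts.

**Lemma 1.** *The following operations preserve realisability. They also preserve $n$-realisability for each fixed $n$.*

(a) *Smooth parameter-dependent changes of coordinates, and rescaling time by a positive constant.*

(b) *Regular limits: passing from systems $X_\varepsilon\to X$ to $X$.*

(c) *Slow limits: passing from the systems*
$$\dot x=f_\varepsilon(x,y),\qquad \varepsilon\dot y=g_\varepsilon(x,y)$$
*to $\dot x=f(x,y_0(x))$. Here $f_\varepsilon\to f$, $g_\varepsilon\to g$, $y_0$ is smooth, $g(x,y_0(x))=0$, and $D_yg(x,y_0(x))$ is Hurwitz. Parameters are included in $x$.*

*Proof.* Parts (a) and (b) follow from the definition. Time is rescaled by scaling all rate constants.

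For (c), change coordinates so that $y_0=0$. Given $(K,r,\delta,R)$, choose a compact neighbourhood $K'=\Omega\times\{|y|\le\rho\}$ of $K\times\{0\}$. The field $(0,g)$ has the manifold of equilibria $\Omega\times\{0\}$, with some normal rate $c>0$.

Fix a small $\varepsilon$ and take a $(K',r+1,\delta',R+1)$-realisation of the $\varepsilon$-system. Write its pulled-back field as $(\tilde f,\tilde g/\varepsilon)$. For small $\varepsilon$ and $\delta'$, the functions $\tilde f,\tilde g$ are as $C^{r+1}$-close to $f,g$ as we wish. In particular, $(\varepsilon\tilde f,\tilde g)$ is $C^{r+1}$-close to $(0,g)$.

By (P) and doubling, there is a locally invariant graph $y=\psi(x)$ over a neighbourhood of $K$, with $\psi$ small in $C^{r+1}$. In the original time its normal rate is $c/(2\varepsilon)$, which we may take to exceed $R+1$. The field on the graph is $\tilde f(x,\psi(x))$, which is $C^r$-close to $f(x,0)$.

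Compose the two embeddings. The linearised flow on the normal bundle of the composite is block triangular, with bounded coupling, and both diagonal blocks decay at rate $R+1$. Variation of constants bounds it by $C(1+t)e^{-(R+1)t}$. So the composite has normal rate $R$. ∎

All limits below are taken one after another, so no uniformity between them is needed.

## 3. From the futile cycle to cascades

A *cascade* with input $v\in\mathbb R$ is a system

$$\dot z_j=\lambda_j\big(e^{\rho_jv}z_{j-1}-z_j\big),\qquad 1\le j\le N,\qquad z_0=1, \tag{2}$$

where $z_j>0$, $\lambda_j>0$ and $\rho_j\ge0$. Throughout, the coefficients of affine functions may depend smoothly on $\mu$.

**Proposition 2.** *For every cascade and every affine function $\ell$, the system consisting of (2) and $\dot v=\ell(z)$ is realisable.*

*Proof.* The mass action system of $\mathcal F_n$ on a positive class is trivially $n$-realisable. We apply Lemma 1 repeatedly.

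**Step 1: the Michaelis–Menten limit** (compare [10]). Take total substrate $1$ and both enzyme totals $\varepsilon$. For arbitrary positive $p_i,q_i,a_i,b_i$, set

$$k_i^+=\frac{2p_i}{\varepsilon},\quad k_i^-=k_i^c=\frac{p_i}{\varepsilon a_i},\qquad l_i^+=\frac{2q_i}{\varepsilon},\quad l_i^-=l_i^c=\frac{q_i}{\varepsilon b_i}.$$

Write $c_i=\varepsilon\bar c_i$, $d_i=\varepsilon\bar d_i$, $\bar e=1-\sum\bar c_i$ and $\bar f=1-\sum\bar d_i$. Then

$$\varepsilon\dot{\bar c}_i=2p_i(\bar es_{i-1}-\bar c_i/a_i),\qquad \varepsilon\dot{\bar d}_i=2q_i(\bar fs_i-\bar d_i/b_i).$$

The equations for the slow variables $s_1,\dots,s_n$ are smooth at $\varepsilon=0$. The fast Jacobian for $\bar c$ is

$$-\operatorname{diag}(2p_is_{i-1})\Big(\operatorname{diag}\big((a_is_{i-1})^{-1}\big)+\mathbf 1\mathbf 1^{\mathsf T}\Big).$$

It is similar to a negative definite matrix, and so is the Jacobian for $\bar d$. The slow limit is

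$$\dot s_i=J_i-J_{i+1},\qquad J_i=\frac{p_is_{i-1}}{1+\sum_ja_js_{j-1}}-\frac{q_is_i}{1+\sum_jb_js_j},$$

where $J_{n+1}=0$ and $s_0=1-\sum_{i\ge1}s_i$.

**Step 2: one-way coupling.** Let

$$A(x)=\alpha_0+\sum_{j=1}^{n-1}\alpha_jx_j,\qquad B(x)=\beta_0+\sum_{j=1}^n\beta_jx_j$$

have positive coefficients. Put $s_i=\sigma^ix_i$ and choose

$$p_i=\frac{\sigma\lambda_i}{\alpha_0},\quad q_i=\frac{\lambda_i}{\beta_0},\quad a_1=\sigma,\quad a_{j+1}=\frac{\alpha_j}{\alpha_0\sigma^j},\quad b_j=\frac{\beta_j}{\beta_0\sigma^j}\qquad(j\ge1).$$

As $\sigma\to0$, each $J_i/\sigma^i$ converges, so $J_{i+1}/\sigma^i\to0$. The regular limit is

$$\dot x_i=\lambda_i\Big(\frac{x_{i-1}}{A(x)}-\frac{x_i}{B(x)}\Big),\qquad x_0=1.$$

**Step 3: signed feedback.** Write $y=x_1$. Replace $A$ by $1+\varepsilon A$ and $B$ by $y+\varepsilon B$, and take $\lambda_1=1/\varepsilon$. The first equation becomes

$$\dot y=\frac{B-yA}{(1+\varepsilon A)(y+\varepsilon B)}.$$

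The regular limit is therefore

$$\dot y=\frac{B(x)}y-A(x),\qquad \dot x_i=\lambda_i\Big(x_{i-1}-\frac{x_i}y\Big)\quad(2\le i\le n). \tag{3}$$

By a further regular limit, $A$ and $B$ may have any nonnegative coefficients, with $A$ still independent of $x_n$.

**Step 4: amplification.** Take integers $m_1,\dots,m_N\ge2$, put $i_j=m_1+\dots+m_j$, and let $n>i_N$. Set $z_j=x_{i_j}$, and let $A$ and $B$ depend only on $z$. Give every other $x_i$ with $i\ge2$ the rate $\lambda_i=1/\varepsilon$.

The fast equilibrium is $x_i=yx_{i-1}$. The fast Jacobian is triangular with diagonal entries $-1/y$. After relabelling the remaining rates, the slow limit is

$$\dot y=\frac{B(z)}y-A(z),\qquad \dot z_j=\frac{\lambda_j}y\big(y^{m_j}z_{j-1}-z_j\big),\qquad z_0=1.$$

This system is $n$-realisable for every $n>i_N$, and hence realisable.

**Step 5: exponentials.** Write $\ell=\ell^+-\ell^-$, where $\ell^\pm$ have positive coefficients. This can be done smoothly in $\mu$, using $c=(c^2+c+1)-(c^2+1)$. Put

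$$y=e^{v/m},\qquad m_j=\lfloor m\rho_j\rfloor+2,\qquad B=\ell^+/m,\qquad A=\ell^-/m.$$

Then $\dot v=\ell^+/y^2-\ell^-/y$. As $m\to\infty$, we have $y\to1$ and $y^{m_j}\to e^{\rho_jv}$. The regular limit is the required system. ∎

## 4. From cascades to all scalar equations

### 4.1 Towers

Given cascade data $\lambda,\rho\in\mathbb R^N$, the *tower* of height $k$ is the system

$$\dot Z_{j,l}=\lambda_j\Big(\sum_{i=0}^l\frac{(\rho_jv)^i}{i!}Z_{j-1,l-i}-Z_{j,l}\Big),\qquad 1\le j\le N,\quad 1\le l\le k. \tag{4}$$

Its variables are real. The conventions are $Z_{j,0}=1$ for $j\ge0$, and $Z_{0,l}=0$ for $l\ge1$. These are the equations for the Taylor coefficients in $\eta$ of the cascade with data $(\lambda,\eta\rho)$.

A *bank* is a finite collection of towers with the same input $v$. It has the form $\dot Z=L(v)Z+b(v)$, where $L(v)$ is triangular with constant negative diagonal. The next lemma shows that a single cascade can run any number of towers in parallel.

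**Lemma 3.** *For every bank and every affine function $\ell$, the bank together with $\dot v=\ell(Z)$ is realisable.*

*Proof.* Call a bank *good* if the following system is realisable for every cascade and every affine $\ell$: the bank with state $Z$, the cascade with state $z$, and $\dot v=\ell(Z,z)$. The empty bank is good by Proposition 2.

It suffices to show that a good bank stays good when one tower is raised from height $k-1$ to height $k$. The case $k=1$ adds a new tower.

Let that tower have data $(\lambda,\rho)$ and length $N$, and let any cascade with state $z$ be given. Prefix this cascade by $N$ stages $\zeta_1,\dots,\zeta_N$ with data $(\lambda,\eta\rho)$. The old bank together with this longer cascade is realisable for every affine feedback.

Replace the coordinates $\zeta_j$ by new coordinates $Z_{j,k}$, defined by

$$\zeta_j=\sum_{l=0}^k\eta^lZ_{j,l}.$$

This change is affine. We may therefore take the feedback to be any prescribed affine function of the new coordinates, independent of $\eta$.

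Substitute into $\dot\zeta_j=\lambda_j(e^{\eta\rho_jv}\zeta_{j-1}-\zeta_j)$ and expand in $\eta$. The terms of order below $k$ cancel by the equations of the old tower. After division by $\eta^k$, what remains is equation (4) for $l=k$, up to $O(\eta)$.

The given cascade is now fed by $\zeta_N=1+O(\eta)$ in place of $z_0=1$. So the regular limit $\eta\to0$ consists of the raised bank, the given cascade and the prescribed feedback. ∎

### 4.2 Banks compute polynomials

For a bounded piecewise continuous input $v:\mathbb R\to\mathbb R$, a bank has a unique bounded solution, called its *response*. It is obtained by iterating the operators

$$(K_\lambda u)(t)=\lambda\int_0^\infty e^{-\lambda s}u(t-s)\,ds.$$

Its value at time $t$ depends only on the input before time $t$.

Fix $d\ge1$ and consider the $d$ towers of length and height one

$$\dot\xi_i=i(v-\xi_i),\qquad 1\le i\le d. \tag{5}$$

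**Lemma 4.** *For every $k\ge1$ there is a bank with state $(\xi,Z)$ that contains (5), and there are global smooth coordinates $(\xi,U,H)$ on its state space, with the following properties.*

(i) *The equations for $U$ and $H$ are*
$$\dot U=L_1(v)U,\qquad \dot H=L_2(v)H+L_3(v)U+h(v,\xi),$$
*where all coefficients are smooth and $L_1(v),L_2(v)$ are Hurwitz for every $v$.*

(ii) *For each polynomial $P$ of degree at most $k$ there are an affine function $\ell_P$ and a vector $\gamma_P$, both linear in $P$, such that $\ell_P(Z)=P(\xi)+\gamma_P\cdot U$ identically.*

*Proof.* We first find $\ell_P$ such that $\ell_P(Z)=P(\xi)$ along every response.

For a nonconstant monomial $\xi^\alpha$, put $\Lambda=\sum_i i\alpha_i$. By (5), every response satisfies

$$\xi^\alpha=\sum_{i:\,\alpha_i>0}\frac{i\alpha_i}{\Lambda}K_\Lambda\big(v\,\xi^{\alpha-e_i}\big).$$

By induction on $m=|\alpha|$, the monomial is a linear combination, independent of $v$, of iterated integrals

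$$I_\lambda=K_{\lambda_m}\big(vK_{\lambda_{m-1}}(\cdots vK_{\lambda_1}v)\big).$$

On the other hand, the tower of length and height $m$ with data $(\lambda,\rho)$ has response

$$Z^\rho_{m,m}=\sum_{i_1+\dots+i_m=m}\ \prod_{j=1}^m\frac{\rho_j^{i_j}}{i_j!}\ K_{\lambda_m}\big(v^{i_m}K_{\lambda_{m-1}}(\cdots K_{\lambda_1}v^{i_1})\big),$$

where $0^0=1$. An alternating sum over $\rho\in\{0,1\}^m$ removes every term in which some $i_j=0$. Hence

$$I_\lambda=\sum_{\rho\in\{0,1\}^m}(-1)^{m-|\rho|}Z^\rho_{m,m}.$$

Let $Z$ consist of all the towers needed for monomials of degree at most $k$, and write $\dot Z=L(v)Z+b(v)$. The formulas above define $\ell_P$ for monomials, and we extend linearly with $\ell_1=1$.

We now construct the coordinates. Let $W$ be the finite-dimensional space of functions spanned by the coordinates of $Z$ and the polynomials in $\xi$ of degree at most $k$. Let $W_0\subset W$ consist of the functions that vanish along every response. It contains each $\ell_P(Z)-P(\xi)$.

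Let $\mathcal L_a$ be differentiation along the bank with constant input $a$. It preserves $W$. It also preserves $W_0$: change any input to the constant $a$ after time $t$, and take the right derivative at $t$.

No nonzero polynomial in $\xi$ belongs to $W_0$. Indeed, the functions $e^{-s},\dots,e^{-ds}$ are linearly independent, so the linear map $v\mapsto\xi(0)$ is onto $\mathbb R^d$.

Let $U$ be a basis of $W_0$. By the preceding paragraph, the parts of its elements that are linear in $Z$ are linearly independent. Complete them to a basis by linear forms $H$ in $Z$. Then

$$(U,H)=TZ+p(\xi),$$

with $T$ invertible and $p$ polynomial. So $(\xi,U,H)$ are global coordinates, and (ii) holds.

Invariance of $W_0$ gives $\dot U=L_1(v)U$. The equations for $(U,H)$ are affine in $(U,H)$, with matrix $TL(v)T^{-1}$. This matrix is Hurwitz and block triangular, which proves (i). ∎

### 4.3 Closing the loop

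**Proposition 5.** *Every smooth family of scalar equations*

$$w^{(d)}=G(w,w',\dots,w^{(d-1)},\mu),$$

*regarded as a first-order system, is realisable.*

*Proof.* By polynomial approximation and Lemma 1(b), we may assume that $G$ is a polynomial. Apply Lemma 4 with $k\ge\max(1,\deg G)$, and multiply all rates in the bank by $1/\varepsilon$. The result is again a bank. By Lemma 3, it is realisable together with

$$\dot v=P(\xi)+\gamma_P\cdot U$$

for every $P$ of degree at most $k$.

Define

$$Q(s)=\prod_{i=1}^d\Big(1+\frac si\Big)=\sum_{j=0}^dq_js^j,\qquad Q_i(s)=\frac{Q(s)}{1+s/i}=\sum_{j=0}^{d-1}q_{ij}s^j.$$

All $q_j$ are positive, and $Q_1,\dots,Q_d$ form a basis of the polynomials of degree less than $d$. So we can replace $(v,\xi)$ by linear coordinates $w_0,\dots,w_d$, defined by

$$v=\sum_{j=0}^dq_j\varepsilon^jw_j,\qquad \xi_i=\sum_{j=0}^{d-1}q_{ij}\varepsilon^jw_j.$$

Since $i(Q-Q_i)=sQ_i$, the equations $\varepsilon\dot\xi_i=i(v-\xi_i)$ become

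$$\dot w_j=w_{j+1}\qquad(0\le j<d). \tag{6}$$

The coordinates $w_0,\dots,w_{d-1}$ are linear functions of $\xi$ alone. We may therefore choose

$$P=\sum_{j=0}^{d-2}q_j\varepsilon^jw_{j+1}+q_{d-1}\varepsilon^{d-1}G(w_0,\dots,w_{d-1},\mu).$$

Put $U=\sigma\hat U$. The remaining equations are

$$
\begin{aligned}
\varepsilon\dot w_d&=\frac{q_{d-1}}{q_d}(G-w_d)+\frac{\sigma\varepsilon^{1-d}}{q_d}\,\gamma_P\cdot\hat U,\\
\varepsilon\dot{\hat U}&=L_1(v)\hat U,\\
\varepsilon\dot H&=L_2(v)H+\sigma L_3(v)\hat U+h(v,\xi).
\end{aligned}
$$

The vector $\gamma_P$ is polynomial in $\mu$, $\varepsilon$ and $\varepsilon^{-1}$. Take $\sigma$ to be a sufficiently high power of $\varepsilon$. Then both terms containing $\sigma$ tend to zero. Also $v\to w_0$ and $\xi_i\to w_0$.

The limiting fast system in $(w_d,\hat U,H)$ is thus affine, with Hurwitz matrix

$$\operatorname{diag}\big(-q_{d-1}/q_d,\ L_1(w_0),\ L_2(w_0)\big).$$

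Its equilibrium has $w_d=G$. By (6), the slow limit is the required equation. ∎

## 5. From scalar equations to all flows

For a vector field $X$ and a function $h$, put

$$\Phi_h=(h,Xh,\dots,X^{N-1}h).$$

At an equilibrium with linearisation $J$, we have $d(X^jh)=dh\,J^j$. If $J$ is a cyclic $m\times m$ matrix, then $dh$ can be chosen so that the first $m$ of these covectors are independent.

**Proof of Theorem A(2).** Choose such an $h$ at $x_0$, and take $N=m$. The maps $\Phi_h$ formed with $X_\mu$ are local coordinates for small $\mu$. In these coordinates the family is a scalar equation of order $m$. Apply Proposition 5. ∎

For the global statement we need two lemmas.

**Lemma 6** (compare [20]). *Let $X$ be a vector field on a closed $m$-manifold $M$ with finitely many equilibria, all with cyclic linearisation. Let $N=2m+1$. Then $\Phi_h$ is an embedding for some smooth $h$.*

*Proof.* Choose a finite-dimensional space $\mathcal H$ of functions that interpolates arbitrary $N$-jets at any two distinct points. Polynomials of sufficiently high degree, restricted to an embedded copy of $M$, will do.

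For $h$ outside a proper algebraic subset of $\mathcal H$, the map $\Phi_h$ separates the equilibria and is an immersion at each of them.

If $X(x)\ne0$, use coordinates near $x$ in which $X=\partial_1$. For $y\ne x$ and $0\ne u\in T_xM$, the linear maps

$$h\mapsto\Phi_h(x)-\Phi_h(y),\qquad h\mapsto D\Phi_h(x)u=\big(\partial_u\partial_1^jh(x)\big)_{0\le j<N}$$

are both onto $\mathbb R^N$. The pairs $(x,y)$ and $(x,u)$ range over manifolds of dimension $2m<N$. By parametric transversality, for almost every $h$ neither expression ever vanishes. So for almost every $h$, the map $\Phi_h$ is an injective immersion of a compact manifold. ∎

**Lemma 7.** *Suppose $\Phi_h$ embeds $M$ in $\mathbb R^N$. For every $R_0>0$ there is a scalar equation of order $N$ for which $\Phi_h(M)$ is invariant, carries the flow of $X$, and has normal rate $R_0$. The construction is smooth in parameters.*

*Proof.* Write a scalar equation as $\dot w=Sw+bG(w)$, where $S$ is the shift matrix and $b$ is the last basis vector. Choose $G_0$ with $G_0\circ\Phi_h=X^Nh$. Then $\Phi_h(M)$ is invariant for $G=G_0$ and carries the flow of $X$. We identify it with $M$.

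Along orbits in $M$, the adjoint variational equation

$$\dot\pi=-\pi(S+b\,dG_0) \tag{7}$$

preserves the conormal bundle, which consists of the row vectors $\pi$ annihilating $TM$. Put $\chi(s)=(1-s)e^{-2R_0s}$. On the conormal space at $x$, define

$$\Gamma_x(\pi)=\int_0^1\chi(s)\,(\pi(s)b)^2\,ds,$$

where $\pi(s)$ solves (7) along the orbit of $x$ with $\pi(0)=\pi$.

This quadratic form is positive definite. Indeed, if $\pi(s)b\equiv0$, then $\dot\pi=-\pi S$. Repeated differentiation gives $\pi S^jb=0$ for all $j$, so $\pi=0$.

We have $\chi(0)=1$, $\chi(1)=0$ and $-\chi'\ge2R_0\chi$. Hence, along solutions of (7),

$$\dot\Gamma\ge-(\pi b)^2+2R_0\Gamma.$$

Using the associated bilinear form, define a conormal vector $\gamma(x)$ by $\Gamma_x(\gamma(x),\pi)=-\pi b$ for all conormal $\pi$. Using a tubular neighbourhood, choose a smooth $G_1$ with $G_1=0$ and $dG_1=\gamma$ on $M$.

Take $G=G_0+G_1$. The flow on $M$ is unchanged. Equation (7) gains the term $-(\pi b)\gamma$, which adds $2(\pi b)^2$ to $\dot\Gamma$. Thus $\dot\Gamma\ge2R_0\Gamma$. By duality, normal vectors contract at rate $R_0$. All choices can be made smoothly in parameters. ∎

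**Proof of Theorem A(3).** Apply Lemma 6 to $X_0$. The same $h$ gives embeddings for $X_\mu$ when $\mu$ lies in a small closed ball $\Omega$. We prove realisability on $M\times\operatorname{int}\Omega$.

Fix $(K,r,\delta,R)$ and double $\Omega$. Let $L$ bound the exponential rates of the linearised flow on $M\times\hat\Omega$. Apply Lemma 7 with

$$R_0>\max\{(r+1)L,\ 2(R+1)\}.$$

By Proposition 5, the resulting scalar family has a $(K',r+1,\delta',R+1)$-realisation for all large $n$, where $K'$ is a compact neighbourhood of the embedded manifolds.

For small $\delta'$, (P) gives an invariant graph for the pulled-back field, with normal rate $R+1$. The field on this graph is $C^r$-close to $X_\mu$. We take the normal fibres inside the slices $\mu=\text{const}$, so that the embedding preserves $\mu$. Composing the embeddings as in Lemma 1(c) gives the required realisation. ∎

**Proof of Theorem A(1).** On a closed manifold, the vector fields whose equilibria are hyperbolic with simple eigenvalues are $C^\infty$-dense. Apply part 3 and Lemma 1(b). On a general manifold, take a compact smooth domain containing $K$ in its interior, cut off the field near the boundary, and extend it by zero to the double. ∎

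**Proof of Corollary B.**

(1) Suppose the bifurcation is defined on $k$-jets. Transverse unfolding means that the equilibrium and bifurcation equations have a nondegenerate zero in the state variables and suitable parameters. This zero, and all strict nondegeneracy inequalities, persist under $C^{k+1}$-small perturbations. Apply Theorem A(2).

(2) We may assume that the flow is on a closed manifold. A hyperbolic attractor persists, up to orbit equivalence, under $C^1$-small perturbations. Theorem A(1) places it in an asymptotically stable compact invariant manifold. It is then an attractor in the whole positive class.

(3) We use the Newhouse–Robinson theorem [16, 18]. It states that a sufficiently differentiable one-parameter family of surface diffeomorphisms which nondegenerately unfolds a quadratic homoclinic tangency of a dissipative saddle has parameter values with infinitely many sinks. This hypothesis is open in the $C^r$ topology on families for large $r$.

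Suspend such a family on a closed surface. The resulting flows have no equilibria, so Theorem A(3) applies. The return maps of a sufficiently accurate realisation still satisfy the hypothesis. Each of their sinks gives a periodic orbit that is stable within the invariant manifold and also normal to it. ∎

## 6. Three sites: proof of Theorem C

**Removing extra sites.** We first show that $\mathcal F_k$ is a slow limit of $\mathcal F_{k+1}$. At site $k+1$ take

$$k^+=2,\qquad l^+=2/\varepsilon,\qquad k^-=k^c=l^-=l^c=1/\varepsilon,$$

and write $(c_{k+1},s_{k+1},d_{k+1})=\varepsilon(C,S,D)$. Then

$$\varepsilon\dot C=2es_k-2C,\qquad \varepsilon\dot S=C-2fS+D,\qquad \varepsilon\dot D=2fS-2D.$$

The limiting fast Jacobian is block triangular. One block is $-2$, and the other has trace $-2f-2$ and determinant $2f$. So it is Hurwitz.

At the fast equilibrium, $C=D=fS=es_k$. The new contribution $-2es_k+C+D$ to $\dot s_k$ therefore vanishes. The conservation laws change by $O(\varepsilon)$. This proves the claim, and by induction $\mathcal F_3$ is $n$-realisable for every $n\ge3$.

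**Keeping two complexes slow.** In $\mathcal F_3$, scale the totals and sites 1 and 2 as in Step 1 of §3. For $g>0$ and $0<\theta<1$, take

$$k_3^+=g,\quad k_3^-=1-\theta,\quad k_3^c=\theta,\qquad l_3^+=\varepsilon^{-2},\quad l_3^-=l_3^c=1.$$

With $c_3=\varepsilon C$, $d_3=\varepsilon D$ and $s_3=\varepsilon^2S$, we obtain

$$\dot C=g\bar es_2-C,\qquad \dot D=\bar fS-2D,\qquad \varepsilon\dot S=\theta C-\bar fS+D.$$

Site 3 contributes $O(\varepsilon)$ to $\dot s_2$. The fast Jacobian is block triangular, with the blocks of Step 1 and the extra eigenvalue $-\bar f$.

The slow limit is the two-site Michaelis–Menten system, with its kinase and phosphatase terms multiplied by $1-C$ and $1-D$, together with the equation for $C$ and $\dot D=\theta C-D$. Apply Step 2 to sites 1 and 2, with $g=g_0/(\alpha_0\sigma^2)$. This gives

$$
\begin{aligned}
\dot x_i&=\lambda_i\Big(\frac{(1-C)x_{i-1}}A-\frac{(1-D)x_i}B\Big)\qquad(i=1,2),\\
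\dot C&=\frac{g_0(1-C)x_2}A-C,\qquad \dot D=\theta C-D.
\end{aligned}
$$

Let $a>1$ and $\theta=1-1/a$. Apply Step 3 with

$$g_0=\varepsilon a,\qquad C=\varepsilon au_1,\qquad D=\varepsilon(a-1)u_2.$$

The regular limit is

$$\dot y=\frac By-A-au_1+(a-1)u_2,\quad \dot x_2=\lambda_2\Big(y-\frac{x_2}y\Big),\quad \dot u_1=x_2-u_1,\quad \dot u_2=u_1-u_2.$$

As in (3), we may take $A=\alpha$ and $B=\beta x_2$ with $\alpha,\beta>0$. The slow limit $\lambda_2\to\infty$ sets $x_2=y^2$. Hence the following family is $n$-realisable on the positive orthant:

$$\dot y=\beta y-\alpha-au_1+(a-1)u_2,\qquad \dot u_1=y^2-u_1,\qquad \dot u_2=u_1-u_2. \tag{8}$$

**A triple zero eigenvalue.** The functions $(y,y',y'')$ are coordinates for (8), because

$$\det\frac{\partial(y',y'')}{\partial(u_1,u_2)}=-(a-1)^2\ne0.$$

Eliminating $u_1$ and $u_2$ gives

$$\Big(1+\frac d{dt}\Big)^2(y'-\beta y+\alpha)=-y^2-2ayy'.$$

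With $x=\beta/2-y$, this is

$$x'''=\mu_1+\mu_2x'+\mu_3x''+x^2+2a\,xx', \tag{9}$$

where

$$\mu_1=\alpha-\beta^2/4,\qquad \mu_2=2\beta-1-a\beta,\qquad \mu_3=\beta-2.$$

The map $(\alpha,\beta,a)\mapsto\mu$ is a local diffeomorphism taking $(1,2,3/2)$ to $0$. At these values, the origin of (9) corresponds to the positive equilibrium $(1,1,1)$ of (8). So (9) is $n$-realisable near the origin of state and parameter space.

Substitute $x=\eta^3\hat x$, $t=\hat t/\eta$ and $\mu=(\eta^6\hat\mu_1,\eta^2\hat\mu_2,\eta\hat\mu_3)$. The last term of (9) acquires a factor $\eta$, and the others keep their form. The regular limit $\eta\to0$ is (1).

**Stable oscillation.** In (1), take $\mu=(-\gamma^2/4,-1,-1)$ and $x=u-\gamma/2$. Then

$$u'''+u''+u'+\gamma u=u^2.$$

At $\gamma=1$ the characteristic polynomial is $\Delta(s)=(s+1)(s^2+1)$. As $\gamma$ increases, the root $\mathrm i$ moves with velocity $-1/\Delta'(\mathrm i)=(1+\mathrm i)/4$, so it crosses the imaginary axis transversely.

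For a critical mode $ze^{\mathrm it}+\bar ze^{-\mathrm it}$, the quadratic correction has constant term $2|z|^2/\Delta(0)$ and second harmonic $z^2e^{2\mathrm it}/\Delta(2\mathrm i)$ plus its conjugate. The coefficient of $z|z|^2$ in the Hopf normal form is therefore

$$\frac2{\Delta'(\mathrm i)}\Big(\frac2{\Delta(0)}+\frac1{\Delta(2\mathrm i)}\Big)=-\frac{27+31\mathrm i}{30}.$$

Its real part is negative, so the bifurcation is supercritical. It persists in every sufficiently accurate realisation. The third eigenvalue and all normal directions are stable, so the resulting cycles are stable in the positive class.

**Horseshoes.** Ibáñez and Rodríguez ([14]; see also [3, Theorem A]) proved that every generic unfolding of the codimension-three nilpotent singularity in $\mathbb R^3$ has Shilnikov saddle-focus homoclinic orbits arbitrarily near the singularity.

Equation (9) is already in the normal form of such an unfolding. At $\mu=0$ its linear part is a single nilpotent block, and the coefficients of $x^2$ and $xx'$ are $1$ and $3$, both nonzero. The coefficients of $1,x',x''$ are independent parameters.

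By Shilnikov's theorem [19], these homoclinic orbits are accompanied by suspended hyperbolic horseshoes. A horseshoe persists under $C^1$-small perturbations, so one occurs in $\mathcal F_n$. ∎

## 7. Proof of Proposition D

Take a vector in the kernel of the Jacobian on the positive class. Let hats denote its components divided by the corresponding equilibrium concentrations. The linearised equations for the complexes give

$$\hat c_i=\hat e+\hat s_{i-1},\qquad \hat d_i=\hat f+\hat s_i.$$

The amount of substrate, free or bound, that carries at least $i$ phosphate groups has derivative $k_i^cc_i-l_i^cd_i$. Hence $\hat c_i=\hat d_i$.

Suppose in addition that $\hat e=\hat f$. Then all $\hat s_i$ equal one number $\hat s$, and all $\hat c_i,\hat d_i$ equal $\gamma=\hat e+\hat s$. Conservation of kinase and substrate gives

$$\hat e=-\gamma\,\frac{\sum c_i}e,\qquad \hat s=-\gamma\,\frac{\sum(c_i+d_i)}{\sum s_i}.$$

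Adding these shows that $\gamma$ is a negative multiple of itself. So $\gamma=0$, and the vector vanishes. The linear functional $\hat e-\hat f$ is thus injective on the kernel. ∎
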